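# The order of magnitude of the range of Carmichael's function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V_\lambda(x)$ be the number of integers up to $x$ that are values of Carmichael's function. Ford, Luca and Pomerance proved that $V_\lambda(x)=x/(\log x)^{\delta+o(1)}$, where $\delta=0.08607\ldots$ is the multiplication table constant. We determine the exact order of magnitude:
$$V_\lambda(x)\asymp \frac{x}{(\log x)^{\delta}\sqrt{\log\log x}}.$$
The same estimate holds for the number of distinct denominators among the Bernoulli numbers of index at most $x$, as computations of Pomerance and Wagstaff had suggested.

## 1. Introduction

Carmichael's function $\lambda(M)$ is the exponent of the group $(\mathbb Z/M\mathbb Z)^\times$. It is the least common multiple of the numbers $\lambda(p^\nu)$ with $p^\nu\,\|\,M$. Here $\lambda(p^\nu)=p^{\nu-1}(p-1)$, except that $\lambda(2^\nu)=2^{\nu-2}$ for $\nu\ge3$. Let $V_\lambda(x)$ be the number of values of $\lambda$ in $[1,x]$, and put
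$$\delta=1-\frac{1+\log\log2}{\log 2},\qquad \mathcal V(x)=\frac{x}{(\log x)^{\delta}\sqrt{\log\log x}}.$$

### Previous results

For Euler's function, the order of magnitude of the number of values up to $x$ was found by Ford [F98]. For $\lambda$, the following was known.

- Erdős, Pomerance and Schmutz [EPS] proved $V_\lambda(x)\ll x/(\log x)^c$ for some $c>0$. Friedlander and Luca [FL] obtained every $c<0.0579\ldots$.
- Luca and Pomerance [LP] proved $x/(\log x)^{0.36}<V_\lambda(x)\le x/(\log x)^{\delta+o(1)}$ for large $x$.
- Ford, Luca and Pomerance [FLP] proved $V_\lambda(x)\ge x/(\log x)^{\delta+o(1)}$. To my knowledge this is the best previous lower bound.
- McNew, Pollack and Pomerance [MPP] showed that $O\big(x(\log y)^{-\delta}(\log\log y)^{-1/2}\big)$ integers up to $x$ have a divisor $p-1>y$. Ford [F17] showed that this is sharp for $y\le x^{1-c}$. With $y=x^{1/\log\log x}$, their bound gives $V_\lambda(x)\ll\mathcal V(x)(\log\log x)^\delta$.

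### New results

**Theorem 1.** For $x\ge16$ we have $V_\lambda(x)\asymp\mathcal V(x)$. The lower bound holds even if one counts only squarefree values $\lambda(M)$ with $M$ squarefree.

Let $F(x)$ be the number of distinct denominators of the Bernoulli numbers $B_n$ with $n$ even and $2\le n\le x$. Pomerance and Wagstaff [PW, Proposition 1] showed that $F(x)$ is the number of values $\lambda(M)\le x$ with $M>2$ squarefree. They deduced that $F(x)=x/(\log x)^{\delta+o(1)}$. They also found that $F(x)/\mathcal V(x)$ stays near $0.48$ for $x=10^5,\dots,10^9$, while remarking that they had no compelling reason to expect the factor $\sqrt{\log\log x}$. Theorem 1 shows that this factor is correct.

**Corollary 2.** For $x\ge16$ we have $F(x)\asymp\mathcal V(x)$.

We also find that the number of prime factors of a typical value is determined up to a bounded error.

**Theorem 3.** Uniformly for $x\ge16$ and $B\ge0$, the number of values $n\le x$ of $\lambda$ with
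$$\Big|\omega(n)-\frac{\log\log x}{\log2}\Big|\ge B$$
is $O\big((3/4)^BV_\lambda(x)+x/\sqrt{\log x}\big)$.

### The method

Say that a prime $\ell$ is *covered in $n$* if $\ell\mid p-1\mid n$ for some prime $p$. If $n$ is squarefree and all its prime factors are covered in $n$, then
$$n=\lambda\Big(\prod_{p-1\mid n}p\Big).\tag{1}$$
The quantity $\mathcal V(x)$ is the order of the number of $n\le x$ with $2^{\omega(n)}\asymp\log x$. Such an integer has, on average, only a bounded number of divisors $p-1$ exceeding a fixed power of $x$. Nevertheless we must cover all of its prime factors while losing only a constant factor.

We start from the approach of Abi Abdallah, Kovaleva, Schlitt and Tardy [AKST] to shifted prime divisors in an interval. They fix the number of prime factors at its critical value and view the count of prime factors on the $\log\log$ scale as a random walk. They then restrict to a barrier event of positive probability and apply the second moment method. In their work, excursions of the walk above its mean are an obstacle, because they inflate the second moment.

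Here we use a barrier event that *requires* such excursions. An excursion produces a divisor of $n$ with a surplus of divisors, and this gives a chance of a shifted prime divisor at each of many subsequent scales. A prime factor lying $s$ scales below $x$ receives about $s^{1/4}$ chances to be covered, each of probability $\gg s^{-1/8}$. The failure probabilities are summable in $s$. Only boundedly many primes near the top remain, and one last shifted prime covers them all.

The use of cofactors without small prime factors comes from [FLP]. Making repeated attempts at successive scales is in the spirit of Maier and Tenenbaum [MT].

**Notation.** The letters $p,\ell$ denote primes. We write $P^+(n)$ and $P^-(n)$ for the largest and smallest prime factors of $n$. We write $\omega(n)$ for the number of distinct prime factors, $\tau(n)$ for the number of divisors, and $\tau_5$ for the five-fold divisor function. Put $g(n)=n/\varphi(n)$. Implied constants are absolute unless indicated otherwise.

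Since $e\log2=2^{1-\delta}$, Stirling's formula gives
$$\frac{x}{\log x}\cdot\frac{(k\log2)^k}{k!}\asymp\mathcal V(x)\qquad\text{whenever }2^k\asymp\log x.\tag{2}$$

## 2. The second moment at one scale

Besides the estimates of Mertens and Brun–Titchmarsh, we use three known results. Let
$$E^*(Y;q)=\max_{2\le u\le Y}\Big|\pi(u;q,1)-\frac{\operatorname{li}(u)}{\varphi(q)}\Big|.$$

**(S1) Lower bound sieve** [FLP, Lemma 2.3]. There is a constant $c_1>0$ such that, for large $t$, $X\ge t^3$ and even $b>0$,
$$\#\{X<h\le2X:\ P^-(h)>t,\ bh+1\text{ prime}\}\ge\frac{c_1X}{\log(bX)\log t}-2\sum_{v\le t^3}3^{\omega(v)}E^*(2bX;bv).$$

**(S2) Bombieri–Vinogradov** [FLP, Corollary 1]. For $Y\ge2$,
$$\sum_{q\le Y^{1/3}}\tau_5(q)E^*(Y;q)\ll \frac{Y}{(\log Y)^5}.$$

**(S3) Upper bound sieve** ([HR, Theorem 2.2]; see also [F17, Lemma 4.4]). For $t\ge2$, $X\ge t^3$ and distinct even $b,b'>0$,
$$\#\{X<h\le2X:\ P^-(h)>t,\ bh+1\text{ and }b'h+1\text{ prime}\}\ll\frac{X\,g(bb'|b-b'|)^2}{(\log t)^3}.$$
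Also, for $Y\ge2$ and $d\ge1$, there are $O(g(d)Y/(\log Y)^2)$ primes $p\le Y$ with $dp+1$ prime.

For large $t$, let $\mathcal X(t)$ be the set of powers of $2$ in $[t^{12},t^{15}]$. Let $\mathcal H(X,t)$ be the set of squarefree $h\in(X,2X]$ with $P^-(h)>t$. Call an even positive integer $b\le t$ *$t$-exceptional* if, for some $X\in\mathcal X(t)$,
$$\#\{h\in\mathcal H(X,t):\ bh+1\text{ prime}\}<\frac{c_1X}{32(\log t)^2}.\tag{3}$$

**Lemma 4.** For large $t$,
$$\sum_{b\ t\text{-exceptional}}\frac{2^{\omega(b)}}b\ll\frac1{\log t}.$$

*Proof.* Fix $X\in\mathcal X(t)$ and a power of two $D<2t$. Suppose that $b\in(D/2,D]$ is even, is at most $t$, and satisfies (3). Only $O(X/t)$ integers $h\le 2X$ with $P^-(h)>t$ fail to be squarefree. Also $\log(bX)\le16\log t$. Hence (S1) gives
$$\sum_{v\le t^3}3^{\omega(v)}E^*(2DX;bv)\gg\frac X{(\log t)^2}.$$
We have $bv\le t^4\le X^{1/3}$ and $\sum_{bv=q}2^{\omega(b)}3^{\omega(v)}\le\tau_5(q)$. By (S2), these $b$ contribute
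$$\ll\frac{(\log t)^2}{DX}\sum_{q\le t^4}\tau_5(q)E^*(2DX;q)\ll\frac1{(\log t)^3}.$$
There are $O((\log t)^2)$ pairs $(X,D)$. ∎

For odd squarefree $a$, define
$$W(a)=\frac1{\tau(a)^2}\sum_{\substack{d,d'\mid a\\ d\ne d'}}g\big(dd'|d-d'|\big)^2.$$

**Lemma 5.** Let $t$ be large, and let $a\le t/2$ be odd and squarefree. Suppose that no even divisor of $2a$ is $t$-exceptional. Let $f\mid a$ and $X\in\mathcal X(t)$. Then the number of $h\in\mathcal H(X,t)$ such that $2dh+1$ is prime for some $d$ with $f\mid d\mid a$ is
$$\gg\frac{X}{\tau(f)^2\log t}\Big(W(a)+\frac{\log t}{\tau(a)}\Big)^{-1}.$$

*Proof.* Let $r(h)$ be the number of such $d$. Put $M_1=\sum r(h)$ and $M_2=\sum r(h)^2$, with both sums over $\mathcal H(X,t)$. Since no $2d$ is exceptional,
$$M_1\gg\frac{\tau(a)}{\tau(f)}\cdot\frac X{(\log t)^2}.$$
By (S3),
$$M_2-M_1\ll\tau(a)^2W(a)\frac X{(\log t)^3}.$$
Therefore
$$\frac{M_2}{M_1^2}\ll\frac{\tau(f)^2\log t}{X}\Big(\frac{\log t}{\tau(a)}+W(a)\Big).$$
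By the Cauchy–Schwarz inequality, $r(h)>0$ for at least $M_1^2/M_2$ values of $h$. ∎

## 3. A random integer with the critical number of prime factors

Let $A\ge1$ be an absolute constant, fixed just below. Let $R\ge10$ be a large integer constant, fixed at the end of Section 4. Throughout Sections 3–5, $x$ is sufficiently large in terms of $R$. The implied constants in Sections 3 and 4 do not depend on $R$.

Put $z=x^{1/15}$. Let $J$ be the largest integer with $18AR\cdot16^{J+1}\le\log z$, and put $k=4J$. Thus
$$2^k=16^J\asymp_R\log x.\tag{4}$$
For $0\le s\le J$ let
$$t_s=\exp\big(A(16^{J+1-s}-1)\big).$$
This sequence decreases, and $t_s^{16}\le t_{s-1}\le t_s^{17}$ for $1\le s\le J$.

For $1\le s\le J$, say that the primes in $(t_s,t_{s-1}]$ have *depth* $s$. Let $\sigma_s$ be the sum of their reciprocals. With $j=J+1-s$, Mertens' theorem gives
$$\sigma_s=\log\Big(16+\frac{15}{16^j-1}\Big)+O\Big(\frac1{A16^j}\Big).$$
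We fix $A$ so large that $\log16\le\sigma_s\le3$ for all $J$ and $s$.

Let $q_1,\dots,q_k$ be independent random primes with
$$\mathbb P(q_i=p)=\frac1{J\sigma_sp}\qquad(p\text{ of depth }s,\ 1\le s\le J).$$
The depth of each $q_i$ is uniform on $\{1,\dots,J\}$. For $0\le s\le J$ define
$$N_s=\#\{i:\ \operatorname{depth}(q_i)\le s\},\qquad a_s=\prod_{\operatorname{depth}(q_i)>s}q_i.$$
In particular $a_0=q_1\cdots q_k$, which is odd. For squarefree $a$ and $d$, the bound $\sigma_s\ge\log 16$ gives
$$\mathbb P(a_0=a)\le\frac{k!}{(J\log16)^k\,a}=\frac{k!}{(k\log2)^k\,a},\tag{5}$$
$$\mathbb P(d\mid a_0)\le\frac1d\Big(\frac k{J\log16}\Big)^{\omega(d)}\le\frac{2^{\omega(d)}}d.\tag{6}$$

**Proposition 6.** If $R$ is large enough, then with probability at least $3/4$ all of the following hold.

- **(a)** $a_0$ is squarefree.
- **(b)** $N_s\le8s$ for $R\le s\le J$, and $N_s\ge2s$ for $R\le s\le J/2$.
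- **(c)** For each integer $s\in(R^4,J]$ there is an integer $T\in[R,s/2]$ with $N_T\le4T-4s^{1/4}$.
- **(d)** $W(a_T)\le(T+R)^{1/8}$ for $0\le T\le J/2$.
- **(e)** No even divisor of $2a_0$ is $t$-exceptional, for $t=z$ or for $t=t_r$ with $1\le r\le J/2$.

Condition (c) is the excursion condition. It says that $a_T$ has at least $4s^{1/4}$ more prime factors than expected.

*Proof.* **Condition (a).** The probability of failure is at most
$$\binom k2\sum_p\mathbb P(q_1=p)^2\le\frac8{(\log16)^2}\sum_{p>e^{15}}\frac1{p^2}<\frac1{100}.$$

**Conditions (b) and (c).** For $s>J/2$ the bound $N_s\le8s$ is trivial. So both conditions depend only on $(N_s)_{s\le J/2}$.

Let $Z_1,Z_2,\dots$ be independent Poisson variables of mean $4$, and put $N_s^*=Z_1+\dots+Z_s$. The sequence $(N_s)_{s\le J}$ has the law of $(N^*_s)_{s\le J}$ conditioned on $N_J^*=4J$. This conditioning multiplies the probability of an event depending on $(N^*_s)_{s\le J/2}$ by at most
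$$\frac{\max_v\mathbb P\big(N^*_J-N^*_{\lfloor J/2\rfloor}=v\big)}{\mathbb P(N_J^*=4J)}\ll1.$$
It therefore suffices to show that, for the unconditioned sequence $(N_s^*)$, the failure probabilities tend to $0$ as $R\to\infty$, uniformly in $J$. For (b), this follows from the strong law of large numbers.

For (c), put $S_T=4T-N_T^*$. We claim that, for $n\ge1$ and $H>0$,
$$\rho:=\mathbb P\Big(\max_{T\le n}S_T<H\Big)\le\frac{2(H+4)}{\sqrt n}.\tag{7}$$
Put $\theta=n^{-1/2}$ and $\psi=4(\theta-1+e^{-\theta})\ge\theta^2$. Then $\exp(\theta S_T-\psi T)$ is a martingale. Stop it when $S_T$ first becomes at least $H$, or at time $n$ if that is earlier. The increments of $S_T$ are at most $4$, so the stopped value of $S_T$ is at most $H+4$. Since $\psi n\ge1$, optional stopping gives
$$1\le e^{\theta(H+4)}\big(1-\rho+\rho e^{-1}\big).$$
Thus $\rho(1-e^{-1})\le\theta(H+4)$, which proves (7).

Apply (7) with $n=2^{i-1}$ and $H=4\cdot2^{(i+1)/4}$. Outside an event of probability $O(2^{-i/4})$, every $s\in[2^i,2^{i+1})$ admits $T\le s/2$ with $S_T\ge4s^{1/4}$. If $s>R^4$, then automatically $T\ge R$, because $S_T\le4T$. Summing over $i$ with $2^{i+1}>R^4$ shows that (c) fails with probability $O(1/R)$.

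**Condition (d).** We show that, uniformly for $0\le T\le J/2$,
$$\mathbb E\big[\mathbf 1_{\text{(a)}}W(a_T)^{16}\big]\ll1.\tag{8}$$
By Markov's inequality, the probability that (a) holds and (d) fails is then $\ll\sum_{T\ge0}(T+R)^{-2}\ll1/R$.

Let $\epsilon_i,\epsilon_i'$ ($1\le i\le k$) be uniform on $\{0,1\}$, independent of each other and of the $q_i$. Put
$$d=\prod_{\operatorname{depth}(q_i)>T}q_i^{\epsilon_i},\qquad d'=\prod_{\operatorname{depth}(q_i)>T}q_i^{\epsilon'_i},\qquad\Delta=dd'|d-d'|.$$
When (a) holds, $(d,d')$ is a uniformly random pair of divisors of $a_T$. By Jensen's inequality, the left side of (8) is at most $\mathbb E[\mathbf 1_{\Delta\ne0}\,g(\Delta)^{32}]$. If $\Delta\neq0$, then $\log\Delta\le3k\log t_0\le17^J$, and so $g(\Delta)\ll J$.

Let $U$ be the event that some index $i$ satisfies $\epsilon_i\ne\epsilon_i'$ and $J/2<\operatorname{depth}(q_i)\le3J/4$. Its complement has probability at most $(9/10)^{4J}$, and therefore contributes $O(1)$ to the expectation.

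On $U$ we use the telescoping identity
$$g(\Delta)^{32}=1+\sum_{p\mid\Delta}\big(g(p)^{32}-1\big)\prod_{\ell\mid\Delta,\ \ell<p}g(\ell)^{32}.$$
By Mertens' theorem, the term indexed by $p$ is $\ll(\log p)^{32}/p\ll p^{-1/2}$. At most $17^J$ primes $p>Y:=17^{2J}$ divide $\Delta$, and together they contribute $O(1)$. Since $\sum p^{-3/2}$ converges, (8) will follow from
$$\mathbb P(U\text{ and }p\mid\Delta)\ll1/p\qquad(p\le Y).\tag{9}$$

By (6), $\mathbb P(p\mid dd')\le2/p$. For the remaining case, condition on all the depths and all the $\epsilon_i,\epsilon_i'$, and suppose that $U$ holds. Take the least index $i$ witnessing $U$, let $s$ be its depth, and condition also on every $q_j$ with $j\ne i$. The variable $q_i$ occurs in exactly one of the products $d,d'$. Hence the conditions $p\nmid dd'$ and $p\mid d-d'$ confine $q_i$ to at most one reduced residue class modulo $p$.

Now $t_s\ge\exp(16^{J/4})\ge Y^2$. By the Brun–Titchmarsh inequality and partial summation, the primes of depth $s$ in that class have reciprocal sum $O(1/p)$. This proves (9), and hence (8).

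**Condition (e).** By (6) and Lemma 4, the probability that (a) holds and (e) fails is
$$\ll\frac1{\log z}+\sum_{r\le J/2}\frac1{\log t_r}\ll16^{-J/2}.$$

Adding the failure probabilities proves the proposition. ∎

Condition (b) also controls sizes. For $R\le T\le J$ it gives
$$\log(2a_T)\le\log2+\sum_{i\ge0}8(T+1+i)16^{-i}\log t_T\le10T\log t_T.\tag{10}$$
Consequently
$$\log(2a_0)\le8R\log t_0+10R\log t_R\le18R\log t_0\le\log z.\tag{11}$$

## 4. Covering all but boundedly many primes

**Proposition 7.** If $R$ is large enough, then with probability at least $1/2$, conditions (a)–(e) hold and every prime factor of $a_0$ of depth greater than $R^4$ is covered in $2a_0$.

*Proof.* Fix integers $s\in(R^4,J]$ and $T\in[R,s/2]$, and put $L=s^{1/4}>R$. Let $\mathcal E_{s,T}$ be the set of possible values $a$ of $a_T$ with the following properties:

1. $a$ is squarefree and has at most $8s$ prime factors of depth $s$.
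2. The number $N=k-\omega(a)$ satisfies $2T\le N\le4T-4L$.
3. $\log(2a)\le10T\log t_T$ and $W(a)\le s^{1/8}$.
4. No even divisor of $2a$ is $t_r$-exceptional for any $1\le r\le T$.

If (a)–(e) hold, then for every $s\in(R^4,J]$ the integer $T$ supplied by (c) satisfies $a_T\in\mathcal E_{s,T}$. Here we use (10) and $T+R\le s$.

Fix $a\in\mathcal E_{s,T}$ and a prime $\ell\mid a$. We claim that, for an absolute constant $c>0$,
$$\mathbb P\big(\ell\text{ is not covered in }2a_0\ \big|\ a_T=a\big)\ll s^{1/2}\exp(-cs^{1/8}).\tag{12}$$

*Step 1: the divisors of $a$ serve many scales.* Let $I$ be the set of integers in $[T-L,\,T-L/2]$. Then $|I|\ge L/3$. Property 2 gives $T\ge2L$, so $I\subset[1,T]$.

Let $r\in I$. Since $T\le L^4$ and $L\ge10$,
$$\log t_r\ge16^{L/2}\log t_T\ge10T\log t_T\ge\log(2a).$$
On the other hand, property 2 gives
$$\tau(a)=2^{4J-N}\ge16^{J-T+L}\ge16^{J-r}\gg\log t_r.$$

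Let $\mathcal A_r$ be the set of $h\in\bigcup_{X\in\mathcal X(t_r)}\mathcal H(X,t_r)$ such that $2dh+1$ is prime for some $d$ with $\ell\mid d\mid a$. The number $t_r$ is large, because $r\le J/2$. Apply Lemma 5 with $t=t_r$ and $f=\ell$, and sum over the $\gg\log t_r$ values of $X$. This gives
$$\sum_{h\in\mathcal A_r}\frac1h\gg s^{-1/8}.\tag{13}$$
Every $h\in\mathcal A_r$ satisfies $h\le t_r^{16}\le t_{r-1}$. It is therefore a product of at most $15$ distinct primes, all of depth $r$.

Let $h_r$ be the product of those $q_i$ that have depth exactly $r$. Then $a_Th_r\mid a_0$. So if $a_T=a$ and $h_r\in\mathcal A_r$ for some $r\in I$, then $\ell$ is covered in $2a_0$.

*Step 2: independence of the scales.* Given $a_T=a$, the other $N$ primes form an independent sample from the law that gives mass $1/(T\sigma_rp)$ to each prime $p$ of depth $r\le T$.

Let $\mathbb P^*$ denote the same experiment with the sample size replaced by a Poisson variable of mean $N$. That variable equals $N$ with probability $\gg N^{-1/2}\gg s^{-1/2}$. Hence, for any event $E$ concerning $h_1,\dots,h_T$,
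$$\mathbb P(E\mid a_T=a)\ll s^{1/2}\,\mathbb P^*(E).\tag{14}$$

Put $\mu=N/T\in[2,4]$. Under $\mathbb P^*$, the multiplicities of the primes are independent Poisson variables, with mean $\mu/(\sigma_rp)$ for $p$ of depth $r$. Thus $h_1,\dots,h_T$ are independent. For $r\in I$ and $h\in\mathcal A_r$,
$$\mathbb P^*(h_r=h)=e^{-\mu}\prod_{p\mid h}\frac\mu{\sigma_rp}\ge\frac{e^{-4}(2/3)^{15}}h.$$
By (13), $\mathbb P^*(h_r\in\mathcal A_r)\gg s^{-1/8}$. Since $|I|\ge s^{1/4}/3$, it follows that
$$\mathbb P^*\big(h_r\notin\mathcal A_r\text{ for all }r\in I\big)\le\exp(-cs^{1/8}).$$
Together with (14), this proves (12).

*Step 3: the union bound.* Sum (12) over the at most $8s$ primes $\ell\mid a$ of depth $s$. Multiply by $\mathbb P(a_T=a)$, and sum over $a\in\mathcal E_{s,T}$, then over $T$ and $s$. The probability that (a)–(e) hold and some prime factor of depth greater than $R^4$ is not covered is
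$$\ll\sum_{s>R^4}s^{5/2}\exp(-cs^{1/8}).$$
The constants are absolute, so this probability is less than $1/4$ when $R$ is large. Proposition 6 completes the proof. ∎

We now fix $R$. From here on it is an absolute constant.

## 5. The lower bound in Theorem 1

The event in Proposition 7 is determined by the value of $a_0$. Let $\mathcal G$ be the set of values for which it occurs. By (5),
$$\sum_{a\in\mathcal G}\frac1a\ge\frac{(k\log2)^k}{2\,k!}.\tag{15}$$

Let $a\in\mathcal G$, and let $f$ be the product of its prime factors of depth at most $R^4$. By (11), (b), (d) and (4), respectively,
$$2a\le z,\qquad\tau(f)\le2^{8R^4},\qquad W(a)\le R^{1/8},\qquad\tau(a)=2^k\gg\log z.$$
By (e), no even divisor of $2a$ is $z$-exceptional.

Let $X$ be the power of $2$ in $(x/(8a),\,x/(4a)]$. Then $z^{14}/4<X\le z^{15}$, so $X\in\mathcal X(z)$. Lemma 5 supplies $\gg x/(a\log x)$ integers $h\in\mathcal H(X,z)$ for which $2dh+1$ is prime for some $d$ with $f\mid d\mid a$.

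For each such $h$, the integer $n=2ah$ is squarefree and at most $x$. The prime $2dh+1$ shows that every prime factor of $2fh$ is covered in $n$. Every other prime factor of $n$ is covered in $2a$, by the definition of $\mathcal G$, and hence is covered in $n$. By (1), $n=\lambda(M)$ for a squarefree $M$, and $M>2$ because $n$ is even.

The integer $n$ determines $(a,h)$, since $2a$ is the product of the prime factors of $n$ not exceeding $z$. By (15), (4) and (2), the number of values obtained is
$$\gg\frac x{\log x}\sum_{a\in\mathcal G}\frac1a\gg\frac x{\log x}\cdot\frac{(k\log2)^k}{k!}\asymp\mathcal V(x).$$
This proves the lower bound for large $x$. For bounded $x\ge16$ it is trivial, since $\lambda(3)=2$. ∎

## 6. The upper bound, and the proof of Theorem 3

We may assume that $x$ is large. Put $y=x^{1/\log\log x}$. The number of $n\le x$ with $P^+(n)\le y$ is
$$\ll x\exp\Big(-\frac{\log x}{2\log y}\Big)=\frac x{\sqrt{\log x}}$$
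by [T, Theorem III.5.1]. The number of $n\le x$ divisible by $p(p-1)$ for some $p>y$ is $O(x/y)$. We discard both sets, and also all $n\le\sqrt x$. In total we discard $O(x/\sqrt{\log x})$ integers.

Let $n=\lambda(M)\le x$ be a remaining value, and write $n=mP$ with $P=P^+(n)$. Then $P\mid\lambda(p^\nu)$ for some $p^\nu\,\|\,M$. The case $p=P$ would give $P(P-1)\mid n$, which has been excluded. Hence $P\mid p-1\mid n$. In other words, $dP+1$ is prime for some $d\mid m$.

Put $y_i=x^{2^{-i}}$ for $i\ge0$, and consider those $n$ with $y_{i+1}<P\le y_i$. Only indices with $y_i>y$ occur, and
$$P^+(m)\le y_i,\qquad m>\sqrt x/y_i,\qquad x/m>y_{i+1}.$$
Fix such an $m$. By Chebyshev's bound and (S3), the number of possible $P$ is
$$\ll\min\Big(\frac x{m\log y_{i+1}},\ \frac{x\,\tau(m)g(m)}{m(\log y_{i+1})^2}\Big)\ll\frac{4^ix}{\varphi(m)\log x}\min\Big(1,\frac{\tau(m)}{\log x}\Big).\tag{16}$$

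Put $K=\lfloor\log\log x/\log2\rfloor$ and $\xi=1/\log y_i\le1/10$. Define the multiplicative function
$$w_i(m)=\frac{m^\xi\,\tau(m)}{2^{\omega(m)}\varphi(m)}.$$
We have $m^\xi\ge\exp(2^{i-1}-1)$ and $\tau(m)\ge2^{\omega(m)}$. So (16) is
$$\ll4^ie^{-2^{i-1}}\frac x{\log x}\,w_i(m)\min\big(1,2^{\omega(m)-K}\big).$$

For $p\le y_i$ we have $p^\xi=1+O(\xi\log p)$. Mertens' estimates therefore give, for an absolute constant $C$,
$$\sum_{p\le y_i}\sum_{\nu\ge1}w_i(p^\nu)\le\Lambda:=\log\log x+C.$$
Hence the sum of $w_i(m)$ over all $m$ with $P^+(m)\le y_i$ and $\omega(m)=j$ is at most $\Lambda^j/j!$. Summing over $i$, the number of remaining values $n$ with $\omega(m)=j$ is
$$\ll\frac x{\log x}\,\beta_j,\qquad\text{where}\quad\beta_j=\frac{\Lambda^j}{j!}\min(1,2^{j-K}).$$

Now $\Lambda=K\log2+O(1)$, and both $\log2$ and $1/\log4$ are less than $3/4$. Thus, for large $x$,
$$\frac{\beta_{j+1}}{\beta_j}=\frac\Lambda{j+1}\le\frac34\quad(j\ge K),\qquad\frac{\beta_{j-1}}{\beta_j}=\frac j{2\Lambda}\le\frac34\quad(1\le j\le K).$$
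Also $x\beta_K/\log x\asymp\mathcal V(x)$ by (2). So the number of remaining values with $\omega(m)=j$ is
$$\ll(3/4)^{|j-K|}\,\mathcal V(x).\tag{17}$$

Summing (17) over $j$ gives
$$V_\lambda(x)\ll\mathcal V(x)+x/\sqrt{\log x}\ll\mathcal V(x).$$
This completes the proof of Theorem 1, and with it Corollary 2.

Finally, $\omega(n)-\omega(m)\in\{0,1\}$. Theorem 3 follows by summing (17) over $|j-K|\ge B-2$ and using the lower bound $V_\lambda(x)\gg\mathcal V(x)$. ∎

## References

Results in [FLP], [F17] and [PW] are numbered as in the arXiv versions.

[AKST] R. Abi Abdallah, V. Kovaleva, J. Schlitt and N. Tardy, *Integers divisible by a shifted prime in a given interval*, arXiv preprint, August 2026.

[EPS] P. Erdős, C. Pomerance and E. Schmutz, *Carmichael's lambda function*, Acta Arith. 58 (1991), 363–385.

[F98] K. Ford, *The distribution of totients*, Ramanujan J. 2 (1998), 67–151.

[F17] K. Ford, *Integers divisible by a large shifted prime*, Acta Arith. 178 (2017), 163–180; arXiv:1604.00281.

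[FLP] K. Ford, F. Luca and C. Pomerance, *The image of Carmichael's λ-function*, Algebra Number Theory 8 (2014), 2009–2026; arXiv:1408.6506.

[FL] J. B. Friedlander and F. Luca, *On the value set of the Carmichael λ-function*, J. Aust. Math. Soc. 82 (2007), 123–131.

[HR] H. Halberstam and H.-E. Richert, *Sieve Methods*, Academic Press, 1974.

[LP] F. Luca and C. Pomerance, *On the range of Carmichael's universal-exponent function*, Acta Arith. 162 (2014), 289–308.

[MT] H. Maier and G. Tenenbaum, *On the set of divisors of an integer*, Invent. Math. 76 (1984), 121–128.

[MPP] N. McNew, P. Pollack and C. Pomerance, *Numbers divisible by a large shifted prime and large torsion subgroups of CM elliptic curves*, Int. Math. Res. Not. (2017), doi:10.1093/imrn/rnw173.

[PW] C. Pomerance and S. S. Wagstaff, Jr., *The denominators of the Bernoulli numbers*, arXiv:2105.13252.

[T] G. Tenenbaum, *Introduction to Analytic and Probabilistic Number Theory*, 3rd ed., American Mathematical Society, 2015.
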